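\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{teoA}{Theorem}
\renewcommand{\theteoA}{\Alph{teoA}}
\newtheorem{corA}[teoA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mt}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[Deformations in dimension 3]{Deformations of partially hyperbolic diffeomorphisms in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
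We classify, up to iterates and deformation, the chain-recurrent partially hyperbolic diffeomorphisms of closed 3-manifolds whose fundamental group is not virtually solvable. If two of them have the same Anosov flow and self orbit equivalence, then their large iterates are joined by paths of partially hyperbolic diffeomorphisms. In particular, an iterate of each one deforms to an example of Bonatti, Gogolev, Hammerlindl and Potrie. We also show that the center bundle is a uniform limit of directions of smooth Anosov flows.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian 3-manifold. A $C^1$ diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} when $Df$ leaves invariant three continuous line fields with $TM=E^s\oplus E^c\oplus E^u$, and some iterate $f^\ell$ satisfies at every point
\[
\|Df^\ell|_{E^s}\|<\min\{1,\|Df^\ell|_{E^c}\|\}\quad\text{and}\quad \max\{1,\|Df^\ell|_{E^c}\|\}<\|Df^\ell|_{E^u}\|.
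\]
It is \emph{chain-recurrent} when $\emptyset$ and $M$ are the only open sets with $f(\overline U)\subset U$. This includes the transitive and the volume preserving cases.

Pujals conjectured that, up to finite lifts and iterates, the transitive examples are deformations of linear Anosov maps, of skew-products, or of time-one maps of Anosov flows (see \cite{BW,BGP}). Counterexamples were found in \cite{BGP,BGHP}. They have the form $\phi_t\circ\varphi\circ\phi_t$, where $\phi$ is an Anosov flow, $t$ is large, and the diffeomorphism $\varphi$ keeps the bundles of $\phi$ in general position.

The topological side of the problem has since been settled. Espitia, Martinchich and Potrie \cite{EMP} treated the maps acting \emph{quasi-isometrically} on a center foliation, meaning that short center arcs have uniformly bounded length under all iterates; see also Feng \cite{F}. Fenley and Potrie \cite{FP} then showed that if $\pi_1(M)$ has exponential growth, every chain-recurrent partially hyperbolic diffeomorphism is a \emph{collapsed Anosov flow}. This notion comes from \cite{BFP}, and we always use its strong version. It provides a topological Anosov flow $\phi$, a \emph{self orbit equivalence} $\beta$ (a homeomorphism permuting the oriented orbits), and a map $h$ homotopic to the identity with $f\circ h=h\circ\beta$. The map $h$ takes orbits to curves tangent to $E^c$, and weak leaves to surfaces tangent to $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$.

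Two self orbit equivalences are in the same \emph{class} if they differ by a map $x\mapsto\phi_{\tau(x)}(x)$ with $\tau$ continuous. By \cite{BFP}, the flow and the class of $\beta$ do not change along a path of partially hyperbolic diffeomorphisms. These results are expressed through continuous maps, and they leave open the question about deformations: are there further invariants, and are there examples that cannot be reached from the known ones? We show that, up to iterates, there are none.

\begin{definition}
We say that $g$ is a \emph{deformation} of $f$, and write $f\sim g$, if a $C^1$-continuous path of partially hyperbolic diffeomorphisms joins $f$ to $g$.
\end{definition}

Our main result is the following.

\begin{teoA}\label{teoA}
Suppose that $\pi_1(M)$ is not virtually solvable. Let $f$ and $g$ be chain-recurrent partially hyperbolic diffeomorphisms of $M$ which, as collapsed Anosov flows, have the same flow and the same class of self orbit equivalences. Then $f^N\sim g^N$ for every large enough $N$.
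\end{teoA}

Neither dynamical coherence nor orientability is assumed. The proof also yields smooth models.

\begin{corA}\label{corB}
Suppose that $\pi_1(M)$ is not virtually solvable and that $f$ is a chain-recurrent partially hyperbolic diffeomorphism of $M$. Then there is a smooth Anosov flow $\phi$ on $M$ such that:
\begin{enumerate}
\item For every large $N$ there is a diffeomorphism $\varphi$, transverse from $\phi_1$ to $\phi_1$ in the sense of \cite{BGHP} (see \S\ref{s.prelim}), such that $f^N\sim\phi_t\circ\varphi\circ\phi_t$ for all large $t$.
\item If $f$ acts quasi-isometrically on a center foliation, then an iterate of $f$ is a deformation of the time-one map $\phi_1$.
\end{enumerate}
\end{corA}

Item (2) gives, on these manifolds, the deformation form of Pujals' conjecture for the class studied in \cite{EMP}.

Both statements follow from Theorem \ref{thmT}, which says that the diffeomorphisms realizing a given orbit equivalence, with the bundles in general position, form a nonempty connected space. For smooth Anosov flows with orientable bundles, such diffeomorphisms were constructed by Bowden and Massoni \cite{BM}. In the appendix to that paper, Barthelm\'e, Fenley and Potrie use them to realize self orbit equivalences by collapsed Anosov flows. Deformations of the Anosov flows themselves are studied in \cite{BM} and by Gu and Shi \cite{GS}. Here we need connectedness, and we need it for bundles that are only continuous and whose integral surfaces may merge.

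In the appendix we prove a second smooth counterpart of the topological classification.

\begin{teoA}\label{teoC}
Suppose that $\pi_1(M)$ is not virtually solvable and that $f$ is a chain-recurrent partially hyperbolic diffeomorphism of $M$. Then there are smooth Anosov vector fields $X_n$ on $M$ such that $\RR X_n$ converges uniformly to $E^c$.
\end{teoA}

The proof of Theorem \ref{teoC} does not use \cite{FP}. So it also gives a short new proof that $M$ carries an Anosov flow.

\section{Some preliminaries}\label{s.prelim}

For each partially hyperbolic diffeomorphism we use a smooth metric for which $\ell=1$ and the bundles are almost orthogonal \cite{G}. We write $e^s,e^c,e^u$ for unit vectors in the bundles, and $\lambda_\sigma^n(x)=\|Df^n|_{E^\sigma(x)}\|$. The strong foliations are $\W^s$ and $\W^u$, and a subscript denotes a closed ball in a leaf. There is $\kappa<1$ such that
\begin{equation}\label{eq.dom}
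\lambda_s^n(x)\le\kappa^n\lambda_c^n(y)\quad\text{and}\quad\lambda_c^n(x)\le\kappa^n\lambda_u^n(y)
\end{equation}
whenever the orbits of $x$ and $y$ stay close up to time $n$.

We mostly work in the universal cover $\mt$ and denote lifts by the same letters. Weak stable leaves of the lifted flow are denoted by $\xi$, and weak unstable leaves by $\eta$.

\begin{definition}\label{def.model}
A partially hyperbolic diffeomorphism $f$ is \emph{modelled on} $(\phi,\beta)$ if $E^c$ is oriented and $f\circ h=h\circ\beta$ for a map $h$ homotopic to the identity, whose lift commuting with $\pi_1(M)$ satisfies:
\begin{enumerate}[(M1)]
\item $h$ maps each orbit homeomorphically onto a curve tangent to $E^c$, preserving orientation.
\item The sets $L_\xi=h(\xi)$ are properly embedded planes forming a branching foliation tangent to $E^{cs}$, and $\xi\mapsto L_\xi$ is a homeomorphism of leaf spaces. The same holds for $K_\eta=h(\eta)$ and $E^{cu}$. Moreover $L_\xi\cap K_\eta=h(\xi\cap\eta)$.
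\item Every arc tangent to $E^c$ lies in the image of an orbit.
\end{enumerate}
\end{definition}

The time-one map of a smooth Anosov flow is modelled on that flow, with $h=\mathrm{id}$. We use the topological classification in the following form.

\begin{thm}[\cite{FP,BFP}]\label{thmFP}
If $\pi_1(M)$ is not virtually solvable and $f$ is chain-recurrent and partially hyperbolic, then $f$ is a collapsed Anosov flow. For any such structure $(\phi,\beta,h)$, the flow is transitive and (M1)--(M3) hold.
\end{thm}

Existence is \cite[Theorem A]{FP}. Properties (M1) and (M2) describe a strong collapsed Anosov flow and its leaf spaces \cite[Theorem B]{BFP}. Property (M3) follows from the uniqueness of the invariant branching foliations \cite[\S 9]{FP} together with \cite[\S 10]{BFP}. By Shannon's theorem \cite{Sh}, we may replace $\phi$ by a smooth Anosov flow, through an orbit equivalence homotopic to the identity.

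A diffeomorphism $k$ is \emph{transverse from $f$ to $g$} if $Dk(E^u_f)\pitchfork E^{cs}_g$ and $Dk(E^{cu}_f)\pitchfork E^s_g$.

\begin{thm}[{\cite[\S 2]{BGHP}}]\label{thmBGHP}
If $k$ is transverse from $f$ to $g$ and $k'$ is transverse from $g$ to $f$, there is $m_0$ such that $k'g^mkf^n$ is partially hyperbolic for all $m,n\ge m_0$.
\end{thm}

This is proved with cone fields, so $m_0$ is uniform on compact families of $k$ and $k'$. The case $g=f$, $k=\mathrm{id}$ shows that $k'f^n$ is partially hyperbolic for large $n$.

Let $f$ be modelled on $(\phi,\beta)$. The following standard facts, and their analogues for the leaves $K_\eta$, come from (M2) and the properness of $h$; see \cite[\S 3]{BFP}.
\begin{enumerate}[(B1)]
\item Each $L_\xi$ is saturated by $\W^s$. A curve transverse to $E^{cs}$ meets it at most once. The leaves that the curve meets form an interval of the leaf space, and the intersection point is monotone in $\xi$.
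\item If $x_j\in L_{\xi_j}$ and $x_j\to x$, then a subsequence of $\xi_j$ converges to some $\xi$ with $x\in L_\xi$. If $\xi_j\to\xi$, $y_j\to y$ and $L_\xi$ meets $\W^u_R(y)$, then for each $R'>R$ the leaf $L_{\xi_j}$ meets $\W^u_{R'}(y_j)$ for large $j$.
\item By (B1), a curve uniformly transverse to $E^{cs}$ does not come back close to itself. So its diameter is large when its length is large. If it is almost tangent to $E^u$ and its endpoints are at a small distance $d$, its length is at most $2d$.
\end{enumerate}

We say that $z'$ is \emph{behind} $z$ if a positively oriented center arc, possibly trivial, goes from $z'$ to $z$.

\begin{lemma}\label{l.stab}
For every $r>0$ there is $r'>0$ with the following property. If $z'$ is behind $z$, then every $L_\xi$ meeting $B(z,r')$ meets $B(z',r)$, and every $K_\eta$ meeting $B(z',r')$ meets $B(z,r)$. In particular, $z\in L_\xi$ implies $z'\in L_\xi$, and $z'\in K_\eta$ implies $z\in K_\eta$.
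\end{lemma}

\begin{proof}
We treat the leaves $L_\xi$. It suffices to find $R$ such that every $L_\xi$ meeting $\W^u_1(z)$ meets $\W^u_R(z')$. Indeed, one then applies this to $f^n(z)$ and $f^n(z')$ for a large $n$ depending only on $r$. By (M3) we can write $z=h(p)$ and $z'=h(\phi_{-t}p)$ with $t\ge0$.

The pairs $(p,q)$ with $h(q)\in\W^u_1(h(p))$ form a compact set modulo $\pi_1(M)$. For such a pair let $\eta\ni p$ and $\xi\ni q$. Since $L_\xi$ meets $K_\eta$, the set $\xi\cap\eta$ is an orbit, and it is backward asymptotic to that of $p$. So $L_\xi$ meets $\W^u_{1/2}(h(\phi_{-t_1}p))$ for some $t_1\ge1$. By (B2) and compactness there is a uniform $T$ such that $L_\xi$ meets $\W^u_1(h(\phi_{-t_1}p))$ for some $t_1\in[1,T]$. Repeating this, we get such times $0=t_0<t_1<t_2<\cdots$ with gaps in $[1,T]$.

If $t_i<t<t_{i+1}$, the line $\W^u(h(\phi_{-t}p))$ separates in the plane $K_\eta$ the two lines corresponding to $t_i$ and $t_{i+1}$. So it meets the connected set $L_\xi\cap K_\eta$. For $t\in[0,T]$, this intersection is at bounded unstable distance by (B2) and compactness. Starting from the times $t_i$, we get the same bound for all $t\geq 0$.
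\end{proof}

\begin{lemma}\label{l.paths}
Let $y:[0,1]\to\mt$ be a Lipschitz path with $y'\in E^s+\RR_{\ge0}e^c$ almost everywhere.
\begin{enumerate}
\item If $K_\eta$ meets $\W^s_{loc}(y(t))$ at a point $\bar y(t)$ for every $t$, then $\bar y$ runs monotonically along a positively oriented center arc, possibly trivial.
\item Every $L_\xi$ containing $y(1)$ contains the whole path.
\end{enumerate}
The symmetric statements hold for paths with derivative in $E^u-\RR_{\ge0}e^c$.
\end{lemma}

\begin{proof}
Fix a smooth foliation $\cS$ by curves almost tangent to $E^s$. For large $n$, define $w_n(t)\in K_\eta$ by letting $f^nw_n(t)$ be the projection of $f^ny(t)$ to $f^nK_\eta$ along $\cS$. Its distance to $f^n\bar y(t)$ is $O(d(f^ny(t),f^n\bar y(t)))$. Iterating backwards and using \eqref{eq.dom}, we see that the orbits of $w_n(t)$ and $\bar y(t)$ are $O(\kappa^n)$-close up to time $n$.

The derivative of $f^ny$ is a nonnegative multiple of $e^c$ of size $O(\lambda_c^n)$, plus a vector of size $O(\lambda_s^n)$. So the derivative of $f^nw_n$ is a vector of $E^{cu}$ of size $O(\lambda_c^n)$, with center component at least $-O(\lambda_s^n)$. By \eqref{eq.dom},
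\[
w_n'\in\RR_{\ge0}e^c+O(\kappa^n).
\]
Since $w_n\to\bar y$ uniformly, looking in small charts shows that the $w_n$ have bounded length. Parametrizing them by arc length and taking a limit gives (1).

Item (2) is local. It follows from (1), Lemma \ref{l.stab}, and the saturation of $L_\xi$ by $\W^s$.
\end{proof}

The last ingredient is a form of Sullivan's duality for cone fields \cite{Su}; compare \cite{FS,BS}. We use Smirnov's decomposition \cite{Sm}: a 1-current which has finite mass, as does its boundary, splits without cancellation into a closed current and an integral of arcs going from the negative to the positive part of its boundary. Moreover, for every $\ell>0$, a closed one is an integral, without cancellation, of arcs of length $\ell$.

\begin{lemma}\label{l.lyap}
\begin{enumerate}
\item Let $C$ be a compact subset of a manifold, with a continuous field $\mathcal C$ of compact convex sets of nonzero tangent vectors. Let $A,B\subset C$ be disjoint compact sets, possibly empty. Suppose that no curve in $C$ with velocity in $\mathcal C$ is defined for infinite time, and that none goes from $B$ to $A$. Then there is a smooth function $\tau$ with $d\tau>0$ on $\mathcal C$, $\tau<0$ on $A$ and $\tau>0$ on $B$.
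\item Let $N$ be a continuous unit vector field on a closed manifold and let $\mu$ be a continuous function. Suppose that, for some $\ell$, the integral of $\mu$ is positive on every arc of length $\ell$ tangent to $N$. Then $\mu+d\sigma(N)>0$ for some smooth function $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, the Hahn--Banach theorem gives positive measures $m$ on $\mathcal C$ and $m'$ on $A\times B$, not both zero, with $\int d\tau(v)\,dm=\int(\tau(a)-\tau(b))\,dm'$ for all $\tau$. Then $m$ defines a nonzero current directed by $\mathcal C$. Its decomposition contains an arc from $B$ to $A$, or arbitrarily long arcs. In the second case a limit gives an infinite curve, since the sets in $\mathcal C$ are convex.

If (2) fails, there is a probability $m$ such that the current $N\,dm$ is closed and $\int\mu\,dm\le0$. Decomposing it into arcs of length $\ell$ gives a contradiction.
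\end{proof}

\section{Transitions between collapsed Anosov flows}\label{s.trans}

Throughout this section and the next, $f$ and $g$ are modelled on $(\phi,\beta_f)$ and $(\phi,\beta_g)$, through maps $h_f$ and $h_g$. We choose lifts with $fh_f=h_f\beta_f$ and $gh_g=h_g\beta_g$. Let $H$ be a lift of any self orbit equivalence of $\phi$. We denote by $\MM$ the quotient of $\mt\times\mt$ by the action $\gamma(x,y)=(\gamma x,H\gamma H^{-1}y)$ of $\pi_1(M)$. Bundles and leaves in the first factor are those of $f$, and in the second factor those of $g$.

\begin{definition}
A pair $(x,y)\in\mt\times\mt$ is \emph{linked} if
\[
y\in L^g_{H\xi}\ \Rightarrow\ L^f_\xi\cap\W^u(x)\neq\emptyset
\qquad\text{and}\qquad
x\in K^f_\eta\ \Rightarrow\ K^g_{H\eta}\cap\W^s(y)\ne\emptyset .
\]
A $C^1$ immersion of a 3-manifold in $\MM$ is \emph{spacelike} if the center components of $v$ and $w$ have positive product for every nonzero tangent vector $(v,w)\in E^{cu}\times E^{cs}$.

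A \emph{transition} is a $C^1$ diffeomorphism $k$ of $M$, together with a lift whose graph is $\pi_1(M)$-invariant, spacelike, and made of linked pairs. The space of transitions is denoted by $\T(f,g;H)$.
\end{definition}

Thus $k$ is spacelike when it is transverse from $f$ to $g$ and satisfies a sign condition: after projecting $Dk(E^{cu}_f)$ to $E^{cu}_g$ along $E^s_g$, the vectors $Dk(e^c_f)$ and $e^c_g$ lie on the same side of $Dk(E^u_f)$.

The space $\T(f,g;H)$ depends only on the actions of $H$ on the orbits and on $\pi_1(M)$. It is immediate that $\mathrm{id}\in\T(f,f;\mathrm{id})$ and that
\begin{equation}\label{eq.resc}
g^m\,\T(f,g;H)\,f^n=\T(f,g;\beta_g^mH\beta_f^n).
\end{equation}

\begin{lemma}\label{l.open}
The linked pairs form an open subset of $\MM$. On each compact subset of it, the intersections in the definition occur in $\W^u_R(x)$ and $\W^s_R(y)$ for a uniform $R$.
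\end{lemma}

\begin{proof}
Let $(x_j,y_j)$ converge to a linked pair $(x,y)$, and let $y_j\in L^g_{H\xi_j}$. By (B2) we may assume that $\xi_j\to\xi$ with $y\in L^g_{H\xi}$. Then $L^f_\xi$ meets $\W^u(x)$, so $L^f_{\xi_j}$ meets $\W^u(x_j)$ at bounded distance for large $j$. The other condition is symmetric.
\end{proof}

\begin{lemma}\label{l.comp}
If $k\in\T(f,g;\mathrm{id})$ and $k'\in\T(g,f;\mathrm{id})$, then $k'g^mk\in\T(f,f;\beta_g^m)$ for all large $m$.
\end{lemma}

\begin{proof}
The image of the flag $E^u_f\subset E^{cu}_f$ by $D(g^mk)$ converges to $E^u_g\subset E^{cu}_g$, and the side given by $e^c$ is preserved. So $k'g^mk$ is spacelike for large $m$.

Suppose that $k'g^mk(x)\in L^f_{\beta_g^m\xi}$. Then $g^m(L^g_\xi)$ meets $\W^u_R(g^mk(x))$, so $L^g_\xi$ contains a point $y$ very close to $k(x)$. By Lemma \ref{l.open} the pair $(x,y)$ is linked, so $L^f_\xi$ meets $\W^u(x)$. The other condition is symmetric.
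\end{proof}

The core of the paper is the following result, proved in \S\ref{s.conn}.

\begin{thm}\label{thmT}
The space $\T(f,g;H)$ is nonempty and path connected.
\end{thm}

\subsection{Proof of Theorem \ref{teoA}}

By Theorem \ref{thmFP} we are in the setting above. We choose lifts so that $\beta_f$ and $\beta_g$ act in the same way on the orbits and on $\pi_1(M)$, and we write $\beta$ for either of them. The idea is to create a block of $g$'s inside the word $f^N$ and to let it grow one letter at a time.

By Theorem \ref{thmT} there are $k\in\T(f,g;\mathrm{id})$ and $k'\in\T(g,f;\mathrm{id})$. Both $kf$ and $gk$ belong to $\T(f,g;\beta)$, so they are joined by a path $k_\theta$ of transitions. Fix $m$ so large that it serves as $m_0$ in Theorem \ref{thmBGHP} for all the pairs $(k_\theta,k')$, and that Lemma \ref{l.comp} applies to $k'g^mk$ and to $kf^mk'$.

By Theorem \ref{thmT} again, $f^m$ is joined to $k'g^mk$ in $\T(f,f;\beta^m)$, and $g^m$ is joined to $kf^mk'$ in $\T(g,g;\beta^m)$. Theorem \ref{thmBGHP} gives, for all large $N$,
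\begin{equation}\label{eq.ends}
f^N\sim k'g^mkf^{N-m}\qquad\text{and}\qquad g^N\sim g^{N-m}kf^mk'.
\end{equation}
For $m\le j<N-m$, the maps $k'g^jk_\theta f^{N-j-1}$ are partially hyperbolic. They join $k'g^jkf^{N-j}$ to $k'g^{j+1}kf^{N-j-1}$. Therefore
\[
f^N\sim k'g^{N-m}kf^m=k'\,(g^{N-m}kf^mk')\,k'^{-1}.
\]
The manifold $M$ is aspherical and $k'$ has a lift commuting with $\pi_1(M)$, so $k'$ is homotopic to the identity. On closed aspherical 3-manifolds homotopic diffeomorphisms are isotopic, by geometrization and \cite{W,Ha,Sc,BO,GMT}. Conjugating by such an isotopy and using \eqref{eq.ends}, we get $f^N\sim g^N$. \qed

\begin{proof}[Proof of Corollary \ref{corB}]
Take $\phi$ smooth in Theorem \ref{thmFP}, and let $k\in\T(f,\phi_1;\mathrm{id})$ and $k'\in\T(\phi_1,f;\mathrm{id})$. For a large $m$, the map $k'\phi_mk$ is joined to the identity in $\T(f,f;\mathrm{id})$. So for large $N$ and all $t\ge m/2$,
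\[
f^N\sim k'\phi_mkf^N\sim k'\phi_{2t}kf^N\sim\phi_t\,(kf^Nk')\,\phi_t .
\]
The second step uses Theorem \ref{thmBGHP} for the family $\phi_\theta k$ with $\theta\in[0,1]$. The third is a conjugation by a map isotopic to the identity. By Lemma \ref{l.comp}, $\varphi=kf^Nk'$ is transverse from $\phi_1$ to $\phi_1$. This proves (1).

In case (2), \cite[Theorem A]{EMP} shows that an iterate $f^K$ is a discretized Anosov flow, since skew-products only exist when $\pi_1(M)$ is virtually solvable. By (M3) its center leaves are the images of the orbits of $\phi$. A lift of $f^K$ commutes with $\pi_1(M)$ and fixes every center leaf, hence every $L_\xi$ and $K_\eta$. So $\beta^K$ has a lift acting trivially on the orbits and on $\pi_1(M)$. The proof of Theorem \ref{teoA} now gives $f^{KN}\sim\phi_N\sim\phi_1$ for large $N$.
\end{proof}

\subsection{The role of the assumptions}

Chain-recurrence and the condition on $\pi_1(M)$ enter the proof of Theorem \ref{teoA} only through Theorem \ref{thmFP}. The conclusion therefore holds for any two diffeomorphisms as in Definition \ref{def.model} with the same flow and class, whether or not the flow is transitive. An extension of the topological classification without recurrence is announced in \cite{FP}; we do not use it.

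The iterate comes from Theorem \ref{thmBGHP}. We do not know whether one can take $N=1$.

\section{The space of transitions}\label{s.conn}

We prove Theorem \ref{thmT} as follows. We first show that one may forget that transitions are invertible. We then build a 4-manifold $P\subset\MM$ which approximates the set of pairs lying on corresponding center curves. It carries a cone field whose closed cross-sections are spacelike. Property (M3) prevents any recurrence of this cone field, and this allows us to move one cross-section to another.

We write $h=h_f$, $h'=h_g\circ H$, $L'_\xi=h'(\xi)$ and $K'_\eta=h'(\eta)$, and we keep $L_\xi$, $K_\eta$ for the leaves of $f$. In $\mt$ we orient the strong bundles of $f$ and $g$ so that they induce, through $h$ and $h'$, the same orientations on the leaf spaces of $\phi$. The objects $\omega$, $N$, $\sigma$ and $F$ below are equivariant up to the signs by which $\pi_1(M)$ acts on these orientations. The conditions imposed on them are convex, so this is arranged by averaging in a finite cover.

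\subsection{From immersions to diffeomorphisms}

A \emph{weak transition} is a spacelike immersion in $\MM$ of a closed 3-manifold $Q$, with image made of linked pairs. It lifts to an equivariant map $(a,b):\widetilde Q\to\mt\times\mt$, where $\widetilde Q$ is the induced cover of $Q$.

\begin{prop}\label{p.straight}
Any path of weak transitions on $Q$, parametrized by $[0,1]$, can be replaced by one for which $a$ and $b$ are local diffeomorphisms. An endpoint of the path which already has this property is left unchanged.
\end{prop}

If $\widetilde Q$ is connected, the new maps $a$ and $b$ are coverings of $\mt$, hence diffeomorphisms. Then $b\circ a^{-1}$ is a transition.

\begin{proof}
We correct $b$ without changing $a$. The symmetric argument then corrects $a$. All estimates will be uniform along the path.

Since $(a,b)$ is spacelike, the induced map $TQ\to TM/E^{cu}_f\oplus TM/E^s_g$ is an isomorphism. So $Db^{-1}(E^s_g)$ is a line field. It is spanned by a unit vector field $N$ with $Da(N)$ positively transverse to $E^{cu}_f$. Fix a smooth 1-form $\omega$ that is positive on $e^s_g$.

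Along an arc tangent to $N$, the point $b$ stays in one stable leaf, while $a$ crosses the leaves $K_\eta$ in increasing order. By Lemma \ref{l.open}, the corresponding leaves $K'_\eta$ cut that stable leaf within a distance $R$ of $b$. By (B1) they also do so in increasing order. Hence $b$ never moves backwards by more than $2R$. If the arc is long, its image by $a$ has large diameter by (B3). By equivariance and compactness, so does its image by $b$. It follows that $\omega(Db\,N)$ has positive integral on all long arcs tangent to $N$. Lemma \ref{l.lyap} gives a smooth function $\sigma$ with
\begin{equation}\label{eq.speed}
\omega(Db\,N)+d\sigma(N)>0 .
\end{equation}
This condition is open and convex, so $\sigma$ can be chosen continuously along the path. At an endpoint where $b$ is a local diffeomorphism, $\omega(Db\,N)$ does not vanish. It is then positive, and we take $\sigma=0$ there.

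Let $\cS$ be a smooth foliation almost tangent to $E^s_g$, and let $\cS_n=g^{-n}\cS$. Its unit tangent field $e_n$ converges to $e^s_g$. Define $b_n(q)$ by moving $b(q)$ along $\cS_n$ through an arc $I$ with $\int_I\omega=\sigma(q)$. This is a $C^1$ map. We claim that $(a,b_n)$ has the required properties for large $n$.

The point $b_n(q)$ converges uniformly to a point of $\W^s(b(q))$. Being linked depends on $y$ only through $\W^s(y)$, so $(a,b_n)$ is linked by Lemma \ref{l.open}.

Modulo $e_n$, the maps $Db$ and $Db_n$ differ by a holonomy of $\cS_n$. So both are onto modulo $e_n$, with a common kernel spanned by a field $N_n\to N$. We have $\omega(Db_nN_n)=\omega(Db\,N_n)+d\sigma(N_n)$, which is positive by \eqref{eq.speed}. Thus $b_n$ is a local diffeomorphism.

It remains to see that $(a,b_n)$ is spacelike. Let $v$ lie in the plane $Da^{-1}(E^{cu}_f)$, and put $w=D(g^nb)v$. It is enough to prove that
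\begin{equation}\label{eq.close}
D(g^nb_n)v=w+o(|w|).
\end{equation}
Indeed, $D(g^nb)$ sends the flag $Da^{-1}(E^u_f)\subset Da^{-1}(E^{cu}_f)$ closer and closer to $E^u_g\subset E^{cu}_g$, with the correct side. By \eqref{eq.close} so does $D(g^nb_n)$, and the spacelike condition is invariant under $Dg$.

The angle between $w$ and $E^{cu}_g$ tends to zero. The arcs $g^j(I)$, $0\le j\le n$, are uniformly transverse to $E^{cu}_g$, so their lengths decrease exponentially with $j$. Parametrize $I$ by $t\in[0,1]$. Let $w_t\in E^{cu}_g$ be the vectors along $g^n(I)$ that correspond to $w$ under the linear holonomy of $\cS$. Then $w_t=w+o(|w|)$. Put $v_t=Dg^{-n}w_t$, so that
\[
Db\,v=v_0+c_0e_n\quad\text{and}\quad Db_nv=v_1+c_1e_n
\]
for some numbers $c_0,c_1$. Differentiating $\int_I\omega=\sigma$ gives
\[
\omega(Db_nv)=\omega(Db\,v)+d\sigma(v)-\int_Id\omega(v_t,e_n).
\]
Since $Db\,v$ is uniformly transverse to $E^s_g$ and has norm comparable to $|v|$, we get
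\[
|c_1|=O\big(|v|+\sup_t|v_t|\big)=O\big(|w|/\min_I\lambda_c^n\big).
\]
Moreover $|Dg^ne_n|=O(\lambda_s^n)$, because $Dg^ne_n$ is uniformly transverse to $E^{cu}_g$. By \eqref{eq.dom}, $c_1Dg^ne_n=O(\kappa^n|w|)$. This proves \eqref{eq.close}.
\end{proof}

\subsection{Tight pairs}

We give $\mt\times\mt$ the maximum distance. Put
\[
\zeta(p,t)=(h(p),h'(\phi_tp)).
\]
Orbits of an Anosov flow are uniformly properly embedded in $\mt$, so $\zeta$ induces a proper map $M\times\RR\to\MM$.

Let $(x,y)$ be linked, and choose $\xi,\eta$ with $y\in L'_\xi$ and $x\in K_\eta$. By (M2), the pair
\[
(\bar x,\bar y)=\big(L_\xi\cap\W^u(x),\ K'_\eta\cap\W^s(y)\big)
\]
equals $\zeta(p,t)$ for some $p$ in the orbit $\xi\cap\eta$ and some $t\in\RR$. We call it a \emph{shadow} of $(x,y)$, and we call $t$ its \emph{time}.

A pair $(x,y)$ is \emph{$(r,\delta)$-tight} if $L_\xi$ meets $B(x,\delta)$ whenever $L'_\xi$ meets $B(y,r)$, and $K'_\eta$ meets $B(y,\delta)$ whenever $K_\eta$ meets $B(x,r)$.

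We now fix some constants, \emph{none of which depends on $H$}. From here on, the constants in $O(\cdot)$ are absolute, and $\eps$ is a sufficiently small absolute constant. Let $r_0$ be small enough that, in exponential charts of radius $10r_0$, the metrics and the bundles of $f$ and $g$ are constant up to an error $\eps$. Let $r\le r_0$ be the radius given by Lemma \ref{l.stab} for $r_0$, valid for both $f$ and $g$. Put $\rho=r/20$ and $\delta=\eps\rho$. Let $\delta_0\le\delta$ be the radius given by Lemma \ref{l.stab} for $\delta$.

To prove connectedness we start from two transitions $k_0,k_1$, with graphs $\Gamma_0,\Gamma_1\subset\MM$. They play no role in the proof that $\T(f,g;H)$ is nonempty.

\begin{lemma}\label{l.norm}
We may assume that, for $j=0,1$:
\begin{enumerate}
\item The points of $\Gamma_j$ and all their shadows are $(r_0,\delta_0)$-tight.
\item If $(x,y),(x',y')\in\Gamma_j$ are at distance $d\le\rho$, then the unstable component of $x'-x$ and the stable component of $y'-y$ are $O(\eps d)$.
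\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq.resc} we may replace $k_j$ by $g^nk_jf^n$ and $H$ by $\beta_g^nH\beta_f^n$. Take $n$ large.

Let $(x,y)$ be in the old graph. A center-stable leaf meeting $B(g^ny,2r_0)$ meets $\W^u_{4r_0}(g^ny)$, so its preimage by $g^n$ passes very close to $y$. By Lemma \ref{l.open}, the corresponding leaf of $f$ meets $\W^u_R(x)$. Its preimage by $f^n$ then meets $B(f^{-n}x,\delta_0/3)$. Together with the symmetric argument, this shows that the points of the new graph are $(2r_0,\delta_0/3)$-tight. Their shadows are within $2\delta_0/3$ of them, which gives (1).

For (2), suppose that the unstable component of $x'-x$ exceeds $10\eps\,d(x,x')$. Then the segment $[x,x']$ makes an angle at least $\eps$ with $E^{cs}_f$. For large $n$, its image by $g^nk_jf^n$ is almost tangent to $E^u_g$ and has length at least $2d(x,x')/\eps$. By (B3), this length is at most $2d(y,y')$. So $d(x,x')\le\eps d$. The stable component is treated symmetrically.
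\end{proof}

Let $Z\subset\MM$ be the set of $(r,\delta)$-tight pairs.

\begin{lemma}\label{l.tight}
\begin{enumerate}
\item If $\zeta(p,t)$ is $(r_0,\delta_0)$-tight, then $\zeta(\phi_{-t_1}p,\,t_1+t+t_2)\in Z$ for all $t_1,t_2\ge0$.
\item There is $T$ such that $\zeta(p,t)\in Z$ whenever $t\ge T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is Lemma \ref{l.stab} together with the choice of $r$ and $\delta_0$.

For (2), suppose that $L'_\xi$ meets the closed ball of radius $r$ around $h'(q)$. Then it meets $\W^u(h'(q))$. By (M2), $\xi$ contains an orbit backward asymptotic to that of $q$. So $L_\xi$ meets $B(h(\phi_{-t}q),\delta_0)$ for some $t\ge 0$. By (B2) and compactness, $t$ can be taken uniformly bounded. By Lemma \ref{l.stab}, $L_\xi$ meets $B(h(\phi_{-t}q),\delta)$ for all larger $t$. The other condition is symmetric.
\end{proof}

Take a maximal $\rho$-separated subset $\{z_i=(x_i,y_i)\}$ of $Z$, and let $V=\bigcup_iB(z_i,3\rho)$. This set contains the $2\rho$-neighborhood of $Z$.

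\begin{lemma}\label{l.F}
All pairs in $V$ are linked, and there is a $C^1$ map $F:V\to\RR^2$ such that:
\begin{enumerate}[(F1)]
\item For every shadow $(\bar x,\bar y)$ of $(x,y)\in V$, the coordinates of $F(x,y)$ are, up to $O(\eps\rho)$, the signed lengths of the unstable arc from $\bar x$ to $x$ and of the stable arc from $\bar y$ to $y$.
\item $dF(v,w)=(v^u,w^s)+O(\eps)|(v,w)|$, where $v^u$ and $w^s$ are the unstable and stable components.
\end{enumerate}
For $j=0,1$ there is also a map $F_j$ satisfying (F1) and (F2) which vanishes on $\Gamma_j$ and equals $F$ outside the $\rho$-neighborhood of $\Gamma_j$.
\end{lemma}

\begin{proof}
On $B(z_i,4\rho)$ put $\Lambda_i(x,y)=((x-x_i)^u,(y-y_i)^s)$, in exponential charts. Let $(x,y)$ be in this ball and let $y\in L'_\xi$. Since $z_i\in Z$, the leaf $L_\xi$ passes within $\delta=\eps\rho$ of $x_i$. Near $x_i$ it is a graph of slope $O(\eps)$ over $E^{cs}(x_i)$. So it meets $\W^u(x)$, and the arc from the intersection point to $x$ has signed length $(x-x_i)^u+O(\eps\rho)$. With the symmetric argument, we see that $(x,y)$ is linked and that $\Lambda_i$ satisfies (F1). It clearly satisfies (F2).

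In particular $\Lambda_i-\Lambda_{i'}=O(\eps\rho)$ where both are defined. The balls $B(z_i,4\rho)$ have bounded overlap. So there is a partition of unity $\chi_i$ on $V$, subordinate to them, with $|d\chi_i|=O(1/\rho)$. Then $F=\sum\chi_i\Lambda_i$ satisfies (F1) and (F2).

By (F1) and tightness, $F=O(\eps\rho)$ on $\Gamma_j$. By (F2) and Lemma \ref{l.norm}(2), $F|_{\Gamma_j}$ is $O(\eps)$-Lipschitz for the ambient distance. Whitney's extension, followed by a cutoff at scale $\rho$, extends it to a $C^1$ map $G_j$ supported in the $\rho$-neighborhood of $\Gamma_j$, with $G_j=O(\eps\rho)$ and $dG_j=O(\eps)$. Take $F_j=F-G_j$.
\end{proof}

Let $P$, $P_0$ and $P_1$ be the zero sets of $F$, $F_0$ and $F_1$. By (F2) they are $C^1$ submanifolds of dimension 4, transverse to $E^u\times E^s$. By (F1), each of their points is within $O(\eps\rho)$ of all its shadows.

\subsection{Causal curves}

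Let $P_*$ be any of these three manifolds. A vector tangent to $P_*$ is \emph{causal} if it belongs to
\[
(E^u-c\,e^c)\times(E^s+(1-c)\,e^c)\qquad\text{for some }c\in[0,1].
\]
By transversality there is exactly one such vector for each $c$. So the causal vectors form a continuous field of segments that avoid $0$. A \emph{causal curve} is a Lipschitz curve in $P_*$ whose velocity is causal almost everywhere.

Any closed hypersurface of $P_*$ that is transverse to all causal vectors is spacelike. It is therefore a weak transition.

\begin{lemma}\label{l.causal}
Let $z:[0,\ell]\to P_*$ be a causal curve. There are $p$, $t$ and nondecreasing functions $t_1,t_2$ vanishing at $0$ such that
\[
\zeta\big(\phi_{-t_1(\theta)}p,\ t_1(\theta)+t+t_2(\theta)\big)
\]
is a shadow of $z(\theta)$ for every $\theta$. Moreover, the causal curves in a given compact subset of $P_*$ have bounded duration.
\end{lemma}

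\begin{proof}
Lift the curve and write $z=(x,y)$. Choose $\xi$ and $\eta$ with $y(\ell)\in L'_\xi$ and $x(\ell)\in K_\eta$. By Lemma \ref{l.paths}(2), these leaves contain the whole paths $y$ and $x$. So they define shadows $(\bar x(\theta),\bar y(\theta))$ which all come from the single orbit $\xi\cap\eta$. By Lemma \ref{l.paths}(1), $\bar x$ moves backwards and $\bar y$ moves forwards along the images of this orbit. This is the first assertion.

If the second fails, a limit gives a causal curve defined on $[0,\infty)$ in a compact set. The sets of admissible leaves $\xi$ and $\eta$ at time $\ell$ are compact intervals which decrease with $\ell$. So one choice works for all $\ell$. Since $\zeta$ is proper, $t_1+t+t_2$ is bounded. Hence $t_1$ and $t_2$ converge, and the shadows converge in $\mt\times\mt$ to a pair $(\bar x,\bar y)$. A limit of time translates of $z$ is then a causal curve inside $\W^u_{loc}(\bar x)\times\W^s_{loc}(\bar y)$. This is impossible, since no causal vector lies in $E^u\times E^s$.
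\end{proof}

Let $D:\MM\to[0,\infty)$ be the distance to a base point. It is a proper function.

\begin{lemma}\label{l.Q}
For every large $D_1$ there are $D_2>D_1$ and a nonempty closed hypersurface $Q\subset P\cap\{D_1<D<D_2\}$ such that:
\begin{enumerate}
\item $Q$ is transverse to all causal vectors, and it meets every path in $P$ from $\{D=D_1\}$ to $\{D=D_2\}$.
\item The preimage $\widetilde Q$ of $Q$ in $\mt\times\mt$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that the times of the shadows of points of $P$ are bounded below. Let $\zeta(p,t)$ be a shadow of $(x,y)\in P$. Since $(x,y)\in V$, the leaf $L_\xi$ meets $B(h(p),r)$ whenever $L'_\xi$ meets $B(y,\rho)$. If $t$ were very negative, Lemma \ref{l.tight}(2), with the two factors exchanged, would force all these leaves $L'_\xi$ to meet $B(h'(\phi_tp),\delta)$. So all center-stable leaves meeting $B(y,\rho)$ would pass within $O(\eps\rho)$ of $y$, which is absurd.

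Since $\zeta$ is proper, it follows that $D$ is large at a point of $P$ exactly when the times of its shadows are large and positive. This has two consequences. First, by Lemma \ref{l.tight}(2), the set $P\cap\{D\ge D_1\}$ lies within $O(\eps\rho)$ of $Z$ when $D_1$ is large. It thus stays away from $\partial V$ and is closed in $\MM$. Second, by Lemma \ref{l.causal}, no causal curve goes from $\{D=D_2\}$ to $\{D=D_1\}$ when $D_2$ is large enough.

Apply Lemma \ref{l.lyap}(1) to the compact set $C=P\cap\{D_1\le D\le D_2\}$. We get a function $\tau$ with $d\tau>0$ on causal vectors, $\tau<0$ on $\{D=D_1\}$ and $\tau>0$ on $\{D=D_2\}$. Then $Q=C\cap\{\tau=0\}$ satisfies (1). It is the boundary of
\[
P^+=(C\cap\{\tau\ge0\})\cup(P\cap\{D\ge D_2\}),
\]
and causal vectors along $Q$ point into $P^+$.

For $t\ge T$, the pair $\zeta(p,t)$ lies in $Z$ and is its own shadow. By (F1) and (F2), in the $\rho$-ball around it $P$ is a single graph of slope $O(\eps)$ over $E^{cs}\times E^{cu}$, passing within $O(\eps\rho)$ of the center. In particular $P^+$ is nonempty. The sets $\zeta(\mt\times[t,\infty))$ are path connected. Following paths in them with these graphs, we see that any two points of the preimage $\widetilde P^+$ at which $D$ is large enough are joined in $\widetilde P^+$. By Lemma \ref{l.causal}, every point of $P^+$ reaches such values of $D$ along a causal curve. So $\widetilde P^+$ is path connected.

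Now take a compact path in $\widetilde P^+$. Along causal curves run backwards from it, the times of the shadows do not increase. So these curves remain in a compact subset of $P^+$ until they reach $Q$. By Lemma \ref{l.causal} they reach it in bounded time, and $Q$ is nonempty. The same holds for the backward orbits of any vector field $Y$ on $P$ that is close enough to a continuous causal field on a large compact set. We take $Y$ smooth for a smooth structure on $P$. It is transverse to $Q$, so its backward flow projects the path continuously to $\widetilde Q$ and fixes the points already in $\widetilde Q$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmT}]
The hypersurface $Q$ is a weak transition and $\widetilde Q$ is connected. By Proposition \ref{p.straight}, $\T(f,g;H)$ is nonempty and $\widetilde Q$ is diffeomorphic to $\mt$.

To join $k_0$ to $k_1$, take $D_1$ larger than the maximum of $D$ on the closed $\rho$-neighborhood of $\Gamma_0\cup\Gamma_1$. Then $P_0$, $P_1$ and $P$ coincide on $\{D\ge D_1\}$. Fix $j$, and note that $\Gamma_j$ is a hypersurface of $P_j$ transverse to all causal vectors.

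Consider a causal curve of $P_j$ starting on $\Gamma_j$. By Lemmas \ref{l.causal}, \ref{l.norm}(1) and \ref{l.tight}(1), each of its points has a shadow in $Z$. So the curve stays away from $\partial V$ and can be continued for all positive time. By Lemma \ref{l.causal} it reaches $\{D=D_2\}$ in uniformly bounded time, and it crosses $Q$ on the way.

As before, the same holds for the orbits of a smooth vector field $Y$ on $P_j$ close to a causal field. Since $Y$ is transverse to the closed hypersurfaces $\Gamma_j$ and $Q$, the first hit map $\Gamma_j\to Q$ is a covering. It lifts to a covering of the simply connected manifold $\widetilde Q$ by the lifted graph, which is connected. So it is a bijection. The orbit arcs from $\Gamma_j$ to $Q$ therefore fill a compact submanifold $W\subset P_j$ with boundary $\Gamma_j\cup Q$. Causal vectors point into $W$ along $\Gamma_j$ and out of $W$ along $Q$.

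By Lemmas \ref{l.causal} and \ref{l.lyap}(1), there is a function $\tau$ on $W$ with $d\tau>0$ on causal vectors. Using collars, choose $C^1$ functions $d_0,d_1\ge0$ on $W$ which vanish exactly on $\Gamma_j$ and on $Q$ respectively, with nonzero differential there. We take them constant outside thin collars, so that $d_0$ is nondecreasing and $d_1$ is nonincreasing along causal vectors. For $\theta\in[0,1]$, the function
\[
(1-\theta)\,e^{\tau}d_0-\theta\,d_1
\]
has positive derivative on causal vectors at each of its zeros. Its zero sets thus form a $C^1$-continuous family of weak transitions, going from $\Gamma_j$ to $Q$.

Concatenating the families for $j=0$ and $j=1$, and parametrizing them by $M$, we get a path of weak transitions from $\Gamma_0$ to $\Gamma_1$. Proposition \ref{p.straight} turns it into a path in $\T(f,g;H)$ from $k_0$ to $k_1$.
\end{proof}

\appendix

\section{Anosov vector fields near the center bundle}

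Here we prove Theorem \ref{teoC}. We combine Sullivan's duality \cite{Su} with a description of Anosov flows by pairs of 1-forms, in the spirit of Mitsumatsu \cite{Mi} and Hozoori \cite{Ho}.

We pass to a finite regular cover and to an iterate, so that $e^s,e^c,e^u$ are global vector fields whose orientations are preserved. Chain-recurrence persists. Orient $M$ by $(e^s,e^c,e^u)$. Superscripts denote evaluation on this frame, as in $\alpha^u=\alpha(e^u)$ and $d\alpha^{cu}=d\alpha(e^c,e^u)$. The value of $\nu\wedge d\alpha$ on the frame is
\begin{equation}\label{eq.wedge}
\nu^s\,d\alpha^{cu}-\nu^c\,d\alpha^{su}-\nu^u\,d\alpha^{cs}.
\end{equation}
Consider the convex cones of smooth 1-forms
\[
\cU_\pm=\{\alpha:\ \alpha^u>0,\ \pm d\alpha^{cu}>0\},\qquad
\cS_\pm=\{\nu:\ \nu^s>0,\ \pm d\nu^{cs}>0\}.
\]
Reversing $e^c$ exchanges the signs.

\begin{lemma}\label{l.dual}
If $\cU_+$ is empty, then $\cS_+$ is not. The same holds for $\cU_-$ and $\cS_-$.
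\end{lemma}

\begin{proof}
If $\cU_+$ is empty, the Hahn--Banach theorem gives positive measures $m_1,m_2$, not both zero, with
\[
\int\alpha^u\,dm_1+\int d\alpha^{cu}\,dm_2=0\quad\text{for every 1-form }\alpha .
\]
Regularize the currents $e^u\,dm_1$ and $e^c\wedge e^u\,dm_2$ by averaging their images, with a smooth density, over a finite-dimensional family of diffeomorphisms $\psi_v$. We take the $\psi_v$ $C^1$-close to the identity, with $v\mapsto\psi_v(x)$ a submersion for each $x$. The second current becomes $\Omega\mapsto\int\nu\wedge\Omega$ for a smooth 1-form $\nu$. By Stokes' theorem the first becomes $\alpha\mapsto-\int\alpha\wedge d\nu$. By \eqref{eq.wedge},
\begin{equation}\label{eq.cones}
|\nu^c|+|\nu^u|\le\nu^s\qquad\text{and}\qquad|d\nu^{cu}|+|d\nu^{su}|\le d\nu^{cs}.
\end{equation}
The form $\nu$ is not identically zero, and it is closed only if $m_1=0$.

By domination, $f_*$ maps both cones in \eqref{eq.cones} strictly into themselves. So the set of smooth solutions of \eqref{eq.cones} is invariant under $g_*$ for every smooth $g$ that is $C^1$-close to $f$. Let $O$ be the open set of points where some solution is nonzero. Then $g(O)\subset O$ for all these $g$, and hence $f(\overline O)\subset O$. By chain-recurrence $O=M$. A finite sum of solutions then has $\nu^s>0$ everywhere.

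If $m_1\ne0$, the same argument applies to the set of points where $d\nu\ne0$ for some solution. Adding the two sums gives an element of $\cS_+$.

If $m_1=0$, we run the argument with closed solutions only, and get a closed form positive on $e^s$. By Tischler's theorem \cite{T}, $M$ fibers over the circle with fibers transverse to $E^s$. Their tangent bundle is isomorphic to $E^{cu}$, so they are tori. Then $\pi_1(M)$ is solvable, which is excluded.
\end{proof}

\begin{lemma}\label{l.excl}
The cones $\cU_+$ and $\cU_-$ cannot both be nonempty. The same holds for $\cS_+$ and $\cS_-$.
\end{lemma}

\begin{proof}
The second assertion is the first one for $f^{-1}$. Suppose that $\alpha_\pm\in\cU_\pm$. By Burago and Ivanov \cite{BI} there is a complete immersed plane $K$ tangent to $E^{cu}$. We orient it by $(e^c,e^u)$ and use its intrinsic distance. It is foliated by unstable leaves, which are properly embedded lines.

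We claim that these lines are uniform quasigeodesics. Let $I$ be a positively oriented unstable arc. Let $J$ be an embedded arc with the same endpoints which meets the leaf of $I$ only there. They bound a disc $\Delta$ with $\partial\Delta=\pm(J-I)$. With the same choice of sign,
\[
\int_J\alpha_\pm-\int_I\alpha_\pm=\pm\int_\Delta d\alpha_\pm\ge0 .
\]
So the length of $I$ is at most a uniform constant times that of $J$. A general arc $J$ can be made transverse to the leaf and cut into arcs of this kind. This proves the claim.

It follows that the leaf space of the unstable foliation in $K$ is Hausdorff, and so it is a line. Fix $x_0\in K$, and let $B$ be the closed ball of radius $R$ around $x_0$. Its unstable saturation $\Sigma$ is a closed strip, bounded by two leaves at distance at least $R$ from $x_0$.

The strip $\Sigma$ has polynomial area growth. Indeed, by the claim, $\Sigma\cap B(x_0,r)\subset\W^u_{Cr}(B)$ for $r\ge R$. For some $n=O(\log r)$, the image of this set by $f^{-n}$ lies in the 1-neighborhood of $f^{-n}(B)$ in $f^{-n}(K)$. That neighborhood is covered by $e^{O(n)}$ balls of radius 2, each of bounded area. Finally, $f^n$ multiplies areas by at most $e^{O(n)}$.

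So Stokes' theorem applies on $\Sigma$ to $\chi\alpha_+$, where $\chi=e^{-c\,d(x_0,\cdot)}$ and $c>0$. We have $|d\chi|\le c\chi$. Taking $c$ small in terms of $\alpha_+$ only, we get
\[
\int_\Sigma\chi\,d\mathrm{Area}\le C\int_{\partial\Sigma}\chi\,d\mathrm{length}\le C'e^{-cR/2}.
\]
The last inequality uses the claim, and $C,C'$ do not depend on $R$. The left side is bounded below, which is a contradiction for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoC}]
By Lemma \ref{l.excl} we may orient $E^c$ so that $\cU_-=\emptyset$. The two lemmas then give, in turn, $\cS_-\ne\emptyset$, $\cS_+=\emptyset$ and $\cU_+\ne\emptyset$. A deck transformation reversing $e^c$ would carry $\cU_+$ to $\pm\,\cU_-$, so there is none. By averaging, we find $\alpha\in\cU_+$ and $\nu\in\cS_-$ that are invariant under the deck group, up to the signs by which it acts on $e^u$ and $e^s$.

Put $\alpha_n=(f^n)^*\alpha$ and $\nu_n=(f^{-n})^*\nu$. Their kernels converge to $E^{cs}$ and $E^{cu}$. By \eqref{eq.wedge} and domination, for large $n$ the form $\nu_n\wedge d\alpha_n$ is positive and comparable to $\lambda_s^{-n}\lambda_c^n\lambda_u^n$. On the other hand, $\alpha_n\wedge d\alpha_n=O(\lambda_s^n\lambda_c^n\lambda_u^n)$. Here $\lambda_s^n\to0$, while $\lambda_s^{-n}=\|Df^{-n}|_{E^s}\|\to\infty$. With the symmetric estimates, we obtain for large $n$
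\begin{equation}\label{eq.liouville}
|\alpha_n\wedge d\alpha_n|<\nu_n\wedge d\alpha_n\qquad\text{and}\qquad|\nu_n\wedge d\nu_n|<\alpha_n\wedge d\nu_n .
\end{equation}
These forms and their exterior derivatives are continuous. Mollifying and averaging, we may assume that the forms are smooth, with the same properties.

Let $X_n$ be the unit vector field close to $e^c$ that spans $\ker\alpha_n\cap\ker\nu_n$. It descends to the original manifold. Write
\[
\iota_{X_n}d\alpha_n=a\,\alpha_n+b\,\nu_n,\qquad \iota_{X_n}d\nu_n=b'\alpha_n-a'\nu_n .
\]
Contracting \eqref{eq.liouville} with $X_n$ gives $|b|<a$ and $|b'|<a'$. In the coordinates $(u,s)=(\alpha_n,\nu_n)$ on $TM/\RR X_n$, the linearized flow is
\[
\dot u=au+bs,\qquad \dot s=b'u-a's .
\]
The cone $|s|\le|u|$ is strictly forward invariant, and $|u|$ grows exponentially in it. The cone $|u|\le|s|$ has the same properties, for $|s|$, in negative time. So the linearized flow on $TM/\RR X_n$ is hyperbolic. For a nonsingular vector field on a closed manifold, this means that $X_n$ is Anosov \cite{D}.
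\end{proof}

\begin{thebibliography}{BGHP}

\bibitem[BFP]{BFP} T. Barthelm\'e, S. Fenley, R. Potrie, \emph{Collapsed Anosov flows and self orbit equivalences}, Comment. Math. Helv. 98 (2023).

\bibitem[BS]{BS} P. Bernard, S. Suhr, \emph{Lyapounov functions of closed cone fields: from Conley theory to time functions}, Comm. Math. Phys. 359 (2018).

\bibitem[BO]{BO} M. Boileau, J.-P. Otal, \emph{Scindements de Heegaard et groupe des hom\'eotopies des petites vari\'et\'es de Seifert}, Invent. Math. 106 (1991).

\bibitem[BGHP]{BGHP} C. Bonatti, A. Gogolev, A. Hammerlindl, R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence}, Geom. Topol. 24 (2020).

\bibitem[BGP]{BGP} C. Bonatti, A. Gogolev, R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples}, Invent. Math. 206 (2016).

\bibitem[BW]{BW} C. Bonatti, A. Wilkinson, \emph{Transitive partially hyperbolic diffeomorphisms on 3-manifolds}, Topology 44 (2005).

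\bibitem[BM]{BM} J. Bowden, T. Massoni, \emph{Topological invariance of Liouville structures for taut foliations and Anosov flows}, with an appendix by T. Barthelm\'e, S. Fenley and R. Potrie, arXiv:2510.15325.

\bibitem[BI]{BI} D. Burago, S. Ivanov, \emph{Partially hyperbolic diffeomorphisms of 3-manifolds with abelian fundamental groups}, J. Mod. Dyn. 2 (2008).

\bibitem[D]{D} C. Doering, \emph{Persistently transitive vector fields on three-dimensional manifolds}, in Dynamical systems and bifurcation theory, Pitman Res. Notes Math. 160 (1987).

\bibitem[EMP]{EMP} M. Espitia, S. Martinchich, R. Potrie, \emph{Quasi-isometric center action in dimension 3}, arXiv:2411.10875.

\bibitem[FS]{FS} A. Fathi, A. Siconolfi, \emph{On smooth time functions}, Math. Proc. Cambridge Philos. Soc. 152 (2012).

\bibitem[F]{F} Z. Feng, \emph{Partially hyperbolic dynamics with quasi-isometric center}, preprint (2024).

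\bibitem[FP]{FP} S. Fenley, R. Potrie, \emph{Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3}, arXiv:2510.15176.

\bibitem[GMT]{GMT} D. Gabai, R. Meyerhoff, N. Thurston, \emph{Homotopy hyperbolic 3-manifolds are hyperbolic}, Ann. of Math. 157 (2003).

\bibitem[G]{G} N. Gourmelon, \emph{Adapted metrics for dominated splittings}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem[GS]{GS} R. Gu, Y. Shi, \emph{The Teichm\"uller space of a 3-dimensional Anosov flow}, arXiv:2602.04249.

\bibitem[Ha]{Ha} A. Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds}, Topology 15 (1976).

\bibitem[Ho]{Ho} S. Hozoori, \emph{Symplectic geometry of Anosov flows in dimension 3 and bi-contact topology}, Adv. Math. 450 (2024).

\bibitem[Mi]{Mi} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).

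\bibitem[Sc]{Sc} P. Scott, \emph{Homotopy implies isotopy for some Seifert fibre spaces}, Topology 24 (1985).

\bibitem[Sh]{Sh} M. Shannon, \emph{Hyperbolic models of transitive topological Anosov flows in dimension three}, Ann. Sci. \'Ec. Norm. Sup\'er.

\bibitem[Sm]{Sm} S. Smirnov, \emph{Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J. 5 (1994).

\bibitem[Su]{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem[T]{T} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970).

\bibitem[W]{W} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\end{thebibliography}

\end{document}
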